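\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Xk}{{\mathcal X}}
\newcommand{\Yk}{{\mathcal Y}}
\newcommand{\Wk}{{\mathcal W}}
\newcommand{\Ek}{{\mathcal E}}
\newcommand{\Uk}{{\mathcal U}}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\newcommand{\gam}{\gamma}
\newcommand{\Gam}{\Gamma}
\newcommand{\om}{\omega}
\newcommand{\sig}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\what}{\widehat}
\newcommand{\Lip}{{\rm Lip}}
\newcommand{\Com}{{\rm Com}}

\begin{document}

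\title[Lebesgue spectrum for regular polygons and Veech surfaces]{Lebesgue spectrum for billiards in regular polygons and geodesic flows on Veech surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a non-arithmetic Veech surface, the geodesic flow on the unit tangent bundle is shown to have countable Lebesgue spectrum on the orthogonal complement of the invariant functions, with polynomial decay of correlations. This determines the spectral type of the billiard flow in every regular polygon. The proof uses the torus which underlies the spectral cocycle, and a spectral gap for the affine group acting on configurations of points.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the spectral type of billiards in polygons and of geodesic flows on translation surfaces. In \cite{BuSo}, Bufetov and Solomyak introduced the {\em spectral cocycle} of a translation flow, a matrix cocycle over a toral extension of the renormalization dynamics. They expressed the local dimension of spectral measures through its Lyapunov exponents and derived a criterion for singularity. A translation flow is one ergodic component of the geodesic flow, and a spectral measure of the geodesic flow is an average, over the direction, of the measures studied in \cite{BuSo}. The question is what this average looks like for a given surface.

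Our main result, Theorem~\ref{th-main}, answers it for all non-arithmetic Veech surfaces: apart from the invariant functions, the spectrum is Lebesgue of infinite multiplicity. In particular, the billiard flow in a regular pentagon has the same spectrum, modulo its first integral, as a Bernoulli flow, although none of its directional flows is mixing \cite{Katok}.

Absolute continuity comes from a power bound on the Littlewood--Paley pieces of the averaged spectral measure, Theorem~\ref{th-LP}. As a corollary, correlations decay polynomially, which gives a quantitative form of a conjecture of Boshernitzan for these surfaces.

\section{Background}

\subsection{Translation flows and billiards}
Let $M$ be a compact translation surface of area one and genus at least two, with set of cone points $\Sigma$; see \cite{MT}. A {\em segment} is a straight segment with no cone point in its interior. For $w\in\R^2$ let $\phi_wx$ be the endpoint of the segment which starts at $x$ and has vector $w$. The map $\phi_w$ is defined almost everywhere and preserves area. Put $e_\theta=(\cos\theta,\sin\theta)$ and $e_\theta^\perp=(\sin\theta,-\cos\theta)$. The {\em geodesic flow} on $M\times S^1$ is
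$$
h_t(x,\theta)=(\phi_{te_\theta}x,\theta).
$$
For an arc $I\subset S^1$, let $L^2_0(M\times I)$ be the space of functions with $\int_MF(x,\theta)\,dx=0$ for a.e.\ $\theta$. Almost every direction is ergodic \cite{KMS}, so this is the orthogonal complement of the invariant functions. The billiard flow in a rational polygon is isomorphic to the flow $h_t$ on $M\times I$, where $M$ is the unfolding (possibly a torus) and $I$ is a fundamental arc for the dihedral group of the polygon.

We write $A\lesssim B$ if $A\le CB$, where $C$ depends only on $M$ unless stated otherwise. The operator norm of a matrix is $\|g\|$. Note that $\|g^{-1}\|=\|g\|$ in $G=SL(2,\R)$.

\subsection{Veech surfaces}
The surface $M$ is a {\em Veech surface} if the derivatives of its affine automorphisms form a lattice in $G$. By \cite{Veech89}, this lattice is not cocompact, the surface decomposes into cylinders in the direction of each cusp, and there are $O(X^2)$ saddle connections of length at most $X$. The surface is {\em non-arithmetic} if the trace field of the lattice is not $\mathbb Q$. The unfolding of the regular $n$-gon is a non-arithmetic Veech surface for $n\ne3,4,6$; see \cite{Veech89,AD}.

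From now on $M$ is a non-arithmetic Veech surface. Non-arithmeticity is used only through the following result.

\begin{theorem}[Avila and Delecroix {\cite[Theorem 2]{AD}}]\label{th-AD}
The flow $t\mapsto\phi_{te_\theta}$ on $M$ is weakly mixing for a.e.\ $\theta$.
\end{theorem}

Fix a free subgroup $\Gam$ of finite index in the lattice and lift it to the affine group. Then $\Gam$ acts both on $M$ and on $\R^2$, and $\gam\circ\phi_w=\phi_{\gam w}\circ\gam$.

\subsection{Periods and the torus}
Triangulate $M$ by saddle connections. Let $\Lam\subset\R^2$ be the group generated by the vectors of the edges, let $r$ be its rank, and let $|\cdot|_\Lam$ be the maximum norm in some $\Z$-basis. The group $\Lam$ contains the vectors of all saddle connections, so it is $\Gam$-invariant. The torus
$$
\T={\rm Hom}(\Lam,\R/\Z)
$$
plays the role of the toral fibre in \cite{BuSo}. Every linear functional on $\R^2$ defines a point of $\T$.

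Place each triangle in the plane by a translation, with its vertices in $\Lam$. This gives a bounded coordinate $z:M\to\R^2$. A segment of length $l$ crosses $O(1+l)$ edges, and at each crossing $z$ jumps by one of finitely many elements of $\Lam$. Hence $z(\phi_wx)-z(x)-w\in\Lam$ and
\begin{equation}\label{z1}
|z(\phi_wx)-z(x)-w|_\Lam\lesssim1+|w|.
\end{equation}
Apply this to the $\gam$-image of an edge, and of a segment joining $x$ to a vertex of its triangle. We obtain $z(\gam x)-\gam z(x)\in\Lam$ and
\begin{equation}\label{z2}
|\gam\lam|_\Lam\lesssim\|\gam\|\,|\lam|_\Lam,\qquad|z(\gam x)-\gam z(x)|_\Lam\lesssim\|\gam\|.
\end{equation}
In a suitable basis of $\R^2$, the absolute periods have coordinates in a number field \cite{GJ,KS}. They have finite index in $\Lam$, since they contain $(\gam-1)\Lam$ for a hyperbolic $\gam$ fixing $\Sigma$ pointwise. Liouville's inequality therefore gives a constant $C_0$ such that
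\begin{equation}\label{liou}
|\lam|\gtrsim|\lam|_\Lam^{-C_0},\qquad\lam\in\Lam\setminus\{0\}.
\end{equation}

\subsection{Spectral measures}
We allow test functions $f$ on $M$ to take values in a separable Hilbert space, with inner product $\langle\cdot,\cdot\rangle$ and norm $|\cdot|$. The norm $\|f\|_\Lip$ is the sum of $\sup|f|$ and the Lipschitz constant. For $v\in\R^2$ and an arc $I$, define positive measures on $\R$ by
$$
\int e^{2\pi i\om t}\,d\sig_{f,v}(\om)=\int_M\langle f(\phi_{tv}x),f(x)\rangle\,dx,\qquad\sig_{f,I}=\int_I\sig_{f,e_\theta}\,d\theta.
$$
For scalar $f$, the measure $\sig_{f,I}$ is the spectral measure of $f(x)1_I(\theta)$ for the geodesic flow. In general it is the sum of such measures over the coordinates of $f$. In total variation, $\|\sig_{f,v}-\sig_{g,v}\|\le\|f-g\|_2(\|f\|_2+\|g\|_2)$.

Fix a smooth even function $\psi$ which equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Let $\Delta_R$ be the operator on measures which multiplies the Fourier transform by $\psi(t/R)-\psi(2t/R)$. It is the convolution with a function whose $L^1$ norm does not depend on $R$.

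\section{Statement of main results}

\subsection{Statement of results}

\begin{theorem}\label{th-main}
Let $M$ be a non-arithmetic Veech surface. For every arc $I\subset S^1$, the geodesic flow has Lebesgue spectrum of infinite multiplicity on $L^2_0(M\times I)$.
\end{theorem}

\begin{theorem}\label{th-LP}
For every non-arithmetic Veech surface $M$ there exist $\beta>0$ and $C$ such that, for every Lipschitz function $f$ of mean zero and every arc $I$,
\begin{equation}\label{eq-LP}
\|\Delta_R\sig_{f,I}\|_{L^1(\R)}\le C\|f\|_\Lip^2\,R^{-\beta},\qquad R\ge1.
\end{equation}
In particular, $\sig_{f,I}$ has a density, which belongs to $L^p(\R)$ for $1\le p<1+\beta$.
\end{theorem}

\begin{corollary}\label{cor-polygon}
The billiard flow in any regular polygon has Lebesgue spectrum of infinite multiplicity on the orthogonal complement of the invariant functions. The same holds for any polygon which unfolds to a non-arithmetic Veech surface.
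\end{corollary}

\begin{corollary}\label{cor-decay}
Let $M$ be a non-arithmetic Veech surface. For Lipschitz functions $F_1,F_2\in L^2_0(M\times S^1)$,
$$
|\langle F_1\circ h_t,F_2\rangle_{L^2}|\lesssim\|F_1\|_\Lip\|F_2\|_\Lip\,|t|^{-\beta/2}.
$$
\end{corollary}

\begin{remark}
(i) By Theorem~\ref{th-main}, a given Lebesgue null set $E\subset\R\setminus\{0\}$ is null for the spectral type of almost every directional flow. A set of positive measure is charged for a positive measure set of directions in every arc.

(ii) The exponent $\beta$ comes from a compactness argument and is not explicit. The proof uses the lattice property in an essential way, and we make no claim about other translation surfaces.
\end{remark}

\subsection{Comparison with earlier work}
Most earlier results concern a single direction. For Masur--Veech almost every surface, the vertical flow has singular spectrum \cite{Veech84} and H\"older spectral measures \cite{Forni,BuSo2}. Weak mixing in almost every direction is proved in \cite{AD} for non-arithmetic Veech surfaces, and the surfaces with this property are characterized in \cite{ACF}.

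Much less is known about the whole geodesic flow. Boshernitzan's conjecture, recorded by Thomine \cite{Thomine}, asserts that on any translation surface it is mixing conditionally on the invariant $\sig$-algebra. This property is called {\em Keplerian shear}. It means that the Fourier transforms of the measures $\sig_{f,I}$, for $f$ of mean zero, tend to zero, which is weaker than absolute continuity. Chaika and Hubert \cite{CH} proved that large circles equidistribute on typical surfaces after averaging over the radius.

Our argument borrows several ideas. The device of measuring Littlewood--Paley pieces in $L^1$, where rescaling costs nothing, and applying a Marstrand-type $L^2$ estimate after renormalization, appears in the work of Jin and Sahlsten \cite{JS} and of Algom, Rodriguez Hertz and Wang \cite{ARW} on projections of fractal measures. Judge and Southerland \cite{JuS} deduced from \cite{AG} a spectral gap for the $G$-action induced from the affine action on $M$. We need a gap on spaces of infinite measure, and prove it directly. The steps of Lemma~\ref{lem-Xi} (positive dimension, full dimension, spectral gap) follow the general pattern of \cite{BFLM}, with a two-point estimate in the spirit of \cite{EM}.

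\subsection{Scheme of the proof}
Write $R=T\tau$, where $\tau$ is a small power of $R$. Cut $I$ into arcs of length $T^{-2}$ and renormalize each arc by an element $\gam\in\Gam$ of norm about $T$. The contribution of the arc to $\|\Delta_R\sig_{f,I}\|_1$ is bounded by the integral of a function $\Phi$ along a line in $\T$, weighted by the square of a twisted Birkhoff integral of $f$. These twisted integrals are the quantities computed by the spectral cocycle. The function $\Phi$ is small in $L^2(\T)$. For a single $\gam$ the weights could concentrate where $\Phi$ is large. We show that after averaging over $\gam$, and at the resolution needed for $\Phi$, they have $L^2$ norm $O(\sqrt{\log\tau})$.

Section~\ref{sec-count} contains counting estimates for $\Gam$. In Section~\ref{sec-gap} we establish the spectral gap, and in Section~\ref{sec-spec} we carry out the scheme above. The theorems are proved in Section~\ref{sec-proofs} and the corollaries in Section~\ref{sec-other}.

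\section{Counting estimates}\label{sec-count}

Let $\Gam_S=\{\gam\in\Gam:\|\gam\|\le S\}$. Since $\Gam$ is a lattice, $\#\Gam_S\asymp S^2$ for $S\ge1$.

\begin{lemma}\label{lem-mu}
There are symmetric probability measures $\mu_S$ on $\Gam$, $S\ge1$, with the following properties.

{\rm(i)} $S^{-2}1_{\Gam_S}\lesssim\mu_S\lesssim S^{-2}1_{\Gam_{4S}}$.

{\rm(ii)} $\mu_S\{\gam:|\gam w|\le\rho\}\lesssim\rho/(S|w|)$ for all $w\ne0$ and $\rho>0$.

{\rm(iii)} If a unitary representation $\pi$ of $\Gam$ has no almost invariant vectors, then $\|\pi(\mu_S)\|\le CS^{-\kappa}$, where $C$ and $\kappa>0$ depend on $\pi$.
\end{lemma}

\begin{proof}
Let $\Uk$ be a small neighborhood of the identity in $G$ and let $B=\{g:\|g\|\le2S\}$, a set of Haar measure $\asymp S^2$. Take $\mu_S(\gam)$ proportional to
$$
|B|^{-1}\int_\Uk\int_\Uk1_B(g_1\gam g_2^{-1})\,dg_1\,dg_2.
$$
This is symmetric and satisfies (i).

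For (ii), the sets $\Uk\gam$ are disjoint, and those in question lie in $\{g:\|g\|\le8S,\ |gw|\le2\rho\}$. Assume $|w|=1$. Haar measure is the product of Lebesgue measure in $v=gw$ and Lebesgue measure on the stabilizer of $w$. So the last set has measure $\lesssim\int_{|v|\le2\rho}S|v|^{-1}dv\lesssim S\rho$.

For (iii), let $\Pi$ be the induced representation of $G$, on functions with $F(g\gam)=\pi(\gam)^{-1}F(g)$. It has no almost invariant vectors (cf.\ \cite[Chapter III, \S1]{Margulis}). Indeed, let $F_n$ be almost invariant unit vectors. Then $|F_n|$ converges to a constant, because $L^2(G/\Gam)$ has a spectral gap. Also $\iint|F_n(g)-F_n(g')|^2\to0$ on compact subsets of $G\times G$. Hence suitable values $F_n(g)$, $g\in\Uk$, are almost invariant for $\pi$, which is excluded.

By the classification of spherical representations, the matrix coefficients of $SO(2)$-invariant unit vectors of $\Pi$ are $O(\|g\|^{-\kappa})$ for some $\kappa\in(0,1)$. Thus $\|\Pi(1_B/|B|)\|=O(S^{-\kappa})$. Put $(\mathcal Ja)(g)=\sum_\gam1_\Uk(g\gam)\pi(\gam)a$. Then $\pi(\mu_S)$ is a bounded multiple of $\mathcal J^*\Pi(1_B/|B|)\mathcal J$, and (iii) follows.
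\end{proof}

Let $a(T,\theta)\in G$ be the matrix which sends $e_\theta^\perp$ to $(T,0)$ and $e_\theta$ to $(0,1/T)$. We call $\theta$ {\em$(T,K)$-good} if $\|a(T,\theta)\gam^{-1}\|\le K$ for some $\gam\in\Gam$. For such $\gam$,
\begin{equation}\label{good}
T/K\le\|\gam\|\le KT,\qquad|\gam e_\theta|\le K/T.
\end{equation}

\begin{lemma}\label{lem-cusp}
{\rm(i)} For $T,K\ge1$, the directions which are not $(T,K)$-good have measure $O(K^{-2})$.

{\rm(ii)} If $x,y\in M$ lie on no saddle connection and $X\ge1$, then there are $O(X^2)$ segments from $x$ to $y$ of length at most $X$, uniformly in $x,y$.
\end{lemma}

\begin{proof}
There are finitely many $g_j\in G$, one for each cusp, with the following properties. The surface $g_jM$ is a union of horizontal cylinders and has a saddle connection with vector $(1,0)$. Every element of $G$, and in particular $a(T,\theta)$, has the form
$$
c\cdot{\rm diag}(1/H,H)\,g_j\gam,\qquad H\ge1,\quad\gam\in\Gam,
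$$
with $c$ in a fixed compact set. Then $\|a(T,\theta)\gam^{-1}\|\lesssim H$. If $H=H(\theta)>K$, then some saddle connection $w$ of $M$ has $|a(T,\theta)w|\lesssim1/K$. This forces $|w|\lesssim T/K$ and confines $\theta$ to a set of measure $O(1/(KT|w|))$. Summing over $w$ gives $|\{\theta:H(\theta)>K\}|\lesssim K^{-2}$, which proves (i).

For (ii) take $T=X$. Consider the segments in question whose direction is within $X^{-2}$ of $\theta$. Under $g_j\gam$ they become segments between two given points of $g_jM$, with horizontal component $O(H)$ and vertical component $O(1/H)$. We claim that there are $O(H)$ of these. This is clear for bounded $H$. For large $H$, such a segment crosses at most one cylinder boundary, so its vertical component takes $O(1)$ values. Fix that value and vary the horizontal component. The endpoint then moves at unit speed along closed horizontal leaves, for time $O(H)$ and with $O(H)$ jumps. It therefore visits a given point $O(H)$ times. Integrating in $\theta$, the total number of segments is $\lesssim X^2\int H(\theta)\,d\theta\lesssim X^2$.
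\end{proof}

\section{Spectral gap for configurations of points}\label{sec-gap}

\subsection{Pairs and parallelograms}
Define
\begin{align*}
\Xk&=\{(x_1,x_2)\in M^2:\ d:=z(x_1)-z(x_2)\in\Lam\},\\
\Yk&=\{(x_1,\dots,x_4)\in M^4:\ d:=z(x_1)-z(x_2)-z(x_3)+z(x_4)\in\Lam\}.
\end{align*}
Equip each space with the product of counting measure in the last coordinate and area in the others. The diagonal action of $\Gam$ preserves these $\sig$-finite measures. By (\ref{z2}), an element $\gam$ replaces $d$ by $\gam d$ plus an element of $\Lam$ of norm $O(\|\gam\|)$.

For $Q\ge1$, let $\Xk(Q)$ and $\Yk(Q)$ be the subsets where $|d|_\Lam\le Q$. They have $O(Q^r)$ points in each fibre, hence measure $O(Q^r)$. Moreover $\gam\Xk(Q)\subset\Xk(C\|\gam\|Q)$.

\begin{prop}\label{prop-compact}
Let $\Wk$ be one of $M^2$, $\Xk$, $\Yk$. Suppose that $F_n$ is bounded in $L^2(\Wk)$ and $\|F_n\circ\gam-F_n\|_2\to0$ for each $\gam\in\Gam$. Then $F_n$ has a subsequence which converges in norm.
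\end{prop}

\begin{proof}
We begin with an observation. Let $V$ be $\Lam\otimes\R$, or a direct sum of copies of $\R^2$ or of its dual. Then
\begin{equation}\label{nomeas}
\text{there is no non-zero finite $\Gam$-invariant measure on }\mathbb P(V).
\end{equation}
Indeed, take unipotents $u_1,u_2\in\Gam$ with different fixed lines. On $V$ they satisfy $(u_i-1)^2=0$ and have no common fixed vector; for $\Lam\otimes\R$ this holds because it holds on $\Lam$. Since $u_i^nv=v+n(u_i-1)v$, Poincar\'e recurrence shows that a $u_i$-invariant measure is carried by the fixed vectors of $u_i$.

Suppose the proposition fails. Any weak limit of $F_n$ is invariant. Subtracting it and normalizing, we may assume that $F_n\to0$ weakly and $\|F_n\|_2=1$. The probability measures $m_n$ with densities $|F_n|^2$ are asymptotically invariant in total variation. We pass to subsequences freely.

First, no mass escapes to $|d|_\Lam=\infty$. Otherwise the direction of $d$ would define a non-zero limit measure on $\mathbb P(\Lam\otimes\R)$. Each $\gam$ acts on $d$ linearly up to a bounded error, so this measure would be invariant, contrary to (\ref{nomeas}).

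Second, no mass escapes to $\Sigma$ in any coordinate. To see this, replace each cone point by its circle of directions. The action of $\Gam$ extends continuously to this compactification of $M\setminus\Sigma$, and the added circles map equivariantly to $\mathbb P(\R^2)$. By (\ref{nomeas}), a limit measure gives them no mass.

Let $\Wk^\circ$ be the set of configurations which avoid $\Sigma$. It is an affine manifold, possibly with countably many components. Local coordinates are given by all the points when $\Wk=M^2$, and by all but the last point otherwise. The group $\Gam$ acts by affine diffeomorphisms with linear part $\gam\oplus\dots\oplus\gam$. We have shown that the $m_n$ are tight on $\Wk^\circ$.

Since $F_n\to0$ weakly, there is a microlocal defect measure \cite{Gerard,Tartar}. This is a positive measure $\nu$ on the cosphere bundle of $\Wk^\circ$ such that $\langle PF_n,F_n\rangle\to\int p\,d\nu$ for every compactly supported classical pseudodifferential operator $P$ of order zero with principal symbol $p$. By tightness, $\nu$ has mass one. Conjugating $P$ by $\gam$ shows that $\nu$ is $\Gam$-invariant. The cotangent bundle is trivial, and the projection of $\nu$ to the fibre contradicts (\ref{nomeas}).
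\end{proof}

\begin{corollary}\label{cor-gap}
There is an invariant set $\Xk_0\subset\Xk$ of finite measure, containing the diagonal, and there is $\kappa\in(0,1)$, such that $\|\pi(\mu_S)\|\lesssim S^{-\kappa}$ for the representations of $\Gam$ on
$$
L^2(\Xk\setminus\Xk_0),\qquad L^2(\Yk),\qquad L^2(M^2)\ominus\mathbb C.
$$
\end{corollary}

\begin{proof}
By Proposition~\ref{prop-compact}, the invariant vectors in $L^2(\Wk)$ form a finite-dimensional space, whose complement has no almost invariant vectors. In particular, $\Xk$ has only finitely many invariant subsets of finite measure, up to null sets. Let $\Xk_0$ be their union. By Lemma~\ref{lem-mu}(iii), it remains to find the invariant vectors for $M^2$ and $\Yk$.

We use Mautner's argument. Let $\Psi_w$ be one of the maps $(\phi_w,{\rm id})$, $({\rm id},\phi_w)$ on $M^2$, or the map $(\phi_w,\phi_w,{\rm id},{\rm id})$ on $\Yk$. It preserves the measure, and $F\circ\Psi_w\to F$ in $L^2$ as $w\to0$. If $F$ is $\Gam$-invariant, then $\|F\circ\Psi_w-F\|_2=\|F\circ\Psi_{\gam w}-F\|_2$. By Lemma~\ref{lem-cusp}(i) and (\ref{good}), $\inf_\gam|\gam e_\theta|=0$ for a.e.\ $\theta$. By Theorem~\ref{th-AD} we can choose such a $\theta$ which is also weakly mixing. Then $F$ is invariant under $\Psi_{te_\theta}$ for all $t$.

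On $M^2$ this makes $F$ constant. On $\Yk$, regard the density $|F|^2$ as a finite measure on $M^2\times M^2$. It is invariant under the product of an ergodic flow and the identity, and its first marginal is absolutely continuous. It is therefore the product of Lebesgue measure in $(x_1,x_2)$ and a measure in $(x_3,x_4)$. Since $\Lam$ is countable, such a product gives no mass to $\Yk$. Hence $F=0$.
\end{proof}

\subsection{Long and short translations rarely commute}
Let $\Com(w)$ be the measure of the set of $(x,y)\in M^2$ for which there is a vector $a$, $|a|\le1$, with $y=\phi_ax$ and $\phi_wy=\phi_a\phi_wx$.

\begin{lemma}\label{lem-com}
For $X\ge1$ we have $\int_{|w|\le X}\Com(w)\,dw\lesssim X^{2-\kappa/4}$.
\end{lemma}

\begin{proof}
By (\ref{z1}), the pairs counted by $\Com(w)$ satisfy $(x,\phi_wx,y,\phi_wy)\in\Yk(Q_0)$ for a constant $Q_0$. Put $H=X^{\kappa/8}$. The vectors $w$ whose direction is not $(X,H)$-good contribute $O(X^2H^{-2})$. Any other $w$ is of the form $\gam^{-1}v$ with $|v|\le H$ and $\gam\in\Gam_{HX}$.

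Let $D$ be the density on $\Yk$ of the image of $dx\,dy\,dv$, $|v|\le H$, under $(x,y,v)\mapsto(x,\phi_vx,y,\phi_vy)$. It has mass $\pi H^2$, and $D\lesssim H^2$ by Lemma~\ref{lem-cusp}(ii). So $\|D\|_2\lesssim H^2$. By Corollary~\ref{cor-gap}, the good directions contribute at most
$$
\sum_{\gam\in\Gam_{HX}}\int_\Yk D\cdot1_{\Yk(Q_0)}\circ\gam^{-1}\lesssim(HX)^{2-\kappa}H^2\le X^{2-\kappa/2}.\qedhere
$$
\end{proof}

\subsection{Equidistribution of pairs}

\begin{lemma}\label{lem-two}
For a.e.\ $(x,x')\in\Xk(Q)$ with $x\ne x'$,
$$
\mu_S\{\gam:\ \gam x\text{ and }\gam x'\text{ are joined by a segment of length}\le\rho\}\lesssim\rho^2+\rho\,Q^{C_0}/S.
$$
\end{lemma}

\begin{proof}
By Lemma~\ref{lem-mu}(ii), the left side is $\lesssim(\rho/S)\sum|w|^{-1}$, where the sum is over the segments $w$ from $x$ to $x'$ with $|w|\le4S\rho$. By Lemma~\ref{lem-cusp}(ii), those with $|w|>1$ contribute $O(S\rho)$ to the sum, and there are $O(1)$ others. Each of the latter has $w\in\Lam\setminus\{0\}$ and $|w|_\Lam\lesssim Q$ by (\ref{z1}). So $|w|^{-1}\lesssim Q^{C_0}$ by (\ref{liou}).
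\end{proof}

Let $\gam_1,\gam_2,\gam_3$ be independent, with laws $\mu_{S_1},\mu_{S_2},\mu_{S_3}$. For a bounded function $f$ on $M$ put
$$
\Xi(f;Q,S_1,S_2,S_3)=\int_{\Xk(Q)\setminus\Xk_0}\bigl|\E\,\langle f(\gam_1\gam_2\gam_3x'),f(\gam_1\gam_2\gam_3x)\rangle\bigr|\,d(x,x').
$$

\begin{lemma}\label{lem-Xi}
If $f$ has mean zero, $\|f\|_\Lip\le1$, and $S\ge Q\ge1$, then
$$
\Xi(f;Q,S^{\kappa/2},S^{2C_0+1},S)\lesssim Q^rS^{-\kappa^2/2}.
$$
\end{lemma}

\begin{proof}
By duality it suffices to integrate the expectation against a function $0\le g\le1$ supported in $\Xk(Q)\setminus\Xk_0$. The result is $\int_\Xk g_2\Psi$, where
$$
g_1=\E\,g\circ\gam_3^{-1},\qquad g_2=\E\,g_1\circ\gam_2^{-1},\qquad\Psi(x,x')=\E\,\langle f(\gam_1x'),f(\gam_1x)\rangle.
$$
We have $\sum_{x'}g_i(x,x')\lesssim Q^r$ for $i=1,2$, and $g_1$ is supported in $\Xk(CS^2)$. The function $\Psi$ has Lipschitz constant $O(S^{\kappa/2})$ on $M^2$. Corollary~\ref{cor-gap} gives
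$$
\|g_1\|_{L^2(\Xk)}^2\lesssim S^{-2\kappa}Q^r,\qquad\|\Psi\|_{L^2(M^2)}\lesssim S^{-\kappa^2/2}.
$$

Let $\rho=S^{-\kappa}$. Subdivide $M$ into triangles of diameter at most $\rho$ and area $\asymp\rho^2$, and let $C(y)$ be the one containing $y$. Define a function on $M^2$ by
$$
k(x,y)=|C(y)|^{-1}\sum_{x'\in C(y)}g_2(x,x').
$$
By Jensen's inequality and the invariance of area,
$$
\|k\|_2^2\lesssim\rho^{-2}\int_M\sum_{x',x''}g_1(x,x')g_1(x,x'')\,\mu_{S_2}\{\gam:C(\gam x')=C(\gam x'')\}\,dx.
$$
The terms with $x'=x''$ contribute $\rho^{-2}\|g_1\|_2^2\lesssim Q^r$. In the other terms the probability is $O(\rho^2)$, by Lemma~\ref{lem-two} and the choice $S_2=S^{2C_0+1}$. Thus $\|k\|_2\lesssim Q^r$, and
$$
\Bigl|\int_\Xk g_2\Psi\Bigr|\le\Bigl|\int_{M^2}k\Psi\Bigr|+O(Q^r\rho S^{\kappa/2})\lesssim Q^rS^{-\kappa^2/2}.\qedhere
$$
\end{proof}

\section{Spectral estimates}\label{sec-spec}

In this section $\tau$ is a large parameter, and
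$$
\eps=\kappa/1000,\qquad K=\tau^\eps,\qquad\delta=K^{-6},\qquad A=8(5r+13).
$$
Let $M_K$ be the set of points at distance at least $1/K$ from $\Sigma$. The open disc of radius $1/K$ about $p\in M_K$ is Euclidean, and we write its points as $p+a$.

\subsection{A function on the torus}
Let $p,q\in M_K$, $\vt\in S^1$ and $w\in\R^2$. Denote by $N_\vt(p,q,w)$ the length of the set of $\xi\in[-\delta,\delta]$ such that $\xi':=\xi-w\cdot e_\vt^\perp\in[-\delta,\delta]$ and
\begin{equation}\label{cross}
\phi_{(w\cdot e_\vt)e_\vt}(p+\xi e_\vt^\perp)=q+\xi'e_\vt^\perp.
\end{equation}
It measures the trajectories from a transversal at $p$ to a transversal at $q$ along which $q$ develops to $p+w$. If it is non-zero, then by (\ref{z1}) we have $w=z(q)-z(p)+\lam_w$, with $\lam_w\in\Lam$ and $|\lam_w|_\Lam\lesssim1+|w|$.

Divide the circle into equal arcs $B$ of length $\asymp K^{-13}$. For $\eta\in\T$ put
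\begin{align*}
P_{B,p,q}(\eta)&=\sum_{\tau K^{-2}\le|w|\le\tau K^6}\Bigl(\int_BN_\vt(p,q,w)\,d\vt\Bigr)e^{-2\pi i\eta(\lam_w)},\\
\Phi_p(\eta)&=\sum_B\int_{M_K}\bigl(|P_{B,p,q}(\eta)|+|P_{B,q,p}(\eta)|\bigr)\,dq.
\end{align*}

\begin{lemma}\label{lem-Phi}
Uniformly in $p$, the function $\Phi_p$ is $O(\tau^2)$, its Lipschitz constant is $O(\tau^3)$, and $\|\Phi_p\|_{L^2(\T)}\lesssim K^{30}\tau^{-\kappa/8}$.
\end{lemma}

\begin{proof}
All sums are over the range of $w$ above. Successive crossings of the transversal at $q$ are at least $1/K$ apart, so $\sum_wN_\vt\lesssim\delta\tau K^7=\tau K$. Together with $|\lam_w|_\Lam\lesssim\tau K^6$, this gives the first two bounds.

Let $\xi_1,\xi_2$ belong to the set measured by $N_\vt(p,q,w)$, and let $|s_1|$, $|s_2|$, $|t-w\cdot e_\vt|$ be at most $\delta$. Then the pair of points $x_i=p+\xi_ie_\vt^\perp+s_ie_\vt$ is counted by $\Com(te_\vt)$. The vector $w$ is determined by $x_1$ and $t$. Hence
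$$
\delta^3\sum_wN_\vt(p,q,w)^2\le\int_{\tau K^{-2}/2\le|t|\le2\tau K^6}\Com(te_\vt)\,dt.
$$
For a given $w$, the function $\vt\mapsto N_\vt$ is supported on a set of measure $O(K^2/\tau)$. Parseval's identity, the Cauchy--Schwarz inequality and Lemma~\ref{lem-com} yield
$$
\|P_{B,p,q}\|_2^2\lesssim\frac{K^2}\tau\int\sum_wN_\vt^2\,d\vt\lesssim\frac{K^{22}}{\tau^2}\int_{|w|\le2\tau K^6}\Com(w)\,dw\lesssim K^{34}\tau^{-\kappa/4}.
$$
It remains to sum the square roots over the $O(K^{13})$ arcs.
\end{proof}

\subsection{Renormalization of a short arc}
For $\gam\in\Gam$, the singular value decomposition gives a direction $\theta_\gam$ and an orthonormal frame $(u_\gam,n_\gam)$ with
$$
\gam e_{\theta_\gam}^\perp=\|\gam\|u_\gam,\qquad\gam e_{\theta_\gam}=n_\gam/\|\gam\|.
$$
Let $\ell_\gam(w)=w\cdot n_\gam$. Given $f$, put $F=f\circ\gam^{-1}$, and for $p\in M_K$ let
$$
F_p(y)=F(p+yn_\gam)\,1_{[-\delta,\delta]}(y),\qquad\what F_p(\om)=\int F_p(y)e^{-2\pi i\om y}\,dy.
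$$
Up to normalization, $\what F_p$ is a twisted Birkhoff integral of $f$ along an orbit segment of length $2\delta\|\gam\|$ in the direction $\theta_\gam$. Define
$$
\Ek_\gam(f)=\int_{M_K}\int_\R\Phi_p(\om\ell_\gam)\,|\what F_p(\om)|^2\,d\om\,dp.
$$
This does not change when the frame is replaced by its negative. If $f$ has Lipschitz constant $L$, then
\begin{equation}\label{flat}
|F(\phi_{su_\gam}x)-F(x)|\le L|s|/\|\gam\|.
\end{equation}

\begin{lemma}\label{lem-window}
Let $T\ge\tau$ and $R=T\tau$. Let $I$ be an arc of length at most $T^{-2}$, and suppose that $\|a(T,\theta)\gam^{-1}\|\le K$ for some $\theta\in I$. If $|f|\le1$ and $f$ has Lipschitz constant $L$, then
$$
\|\Delta_R\sig_{f,I}\|_1\lesssim T^{-2}\bigl(K^{-1}+KL/T+K^{30}\Ek_\gam(f)\bigr).
$$
\end{lemma}

\begin{proof}
We omit the subscript $\gam$ from $u,n,\ell$. By (\ref{good}), for a suitable sign of the frame every $\theta\in I$ is of the form $\theta_\gam+\alpha$ with $|\alpha|\lesssim K^2T^{-2}$. Then
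$$
\gam e_\theta=\frac{\cos\alpha}{\|\gam\|}\,v,\qquad v=n-(\|\gam\|^2\tan\alpha)\,u.
$$
Let $\vt$ be the direction of $v$ and $c=c(\vt)=\ell(e_\vt)$. Then $v=e_\vt/c$ and $K^{-4}\lesssim c\le1$.

The measure $\sig_{f,e_\theta}$ is the image of $\sig_{F,v}$ under multiplication by $\cos\alpha/\|\gam\|$. Since $\int|\om|\,d\sig_{f,e_\theta}\lesssim L$, dropping the factor $\cos\alpha$ changes $\Delta_R\sig_{f,e_\theta}$ by $O(R\alpha^2L)=O(KL/T)$ in $L^1$. Dilations preserve the $L^1$ norm. So it suffices to estimate $\|\Delta_{\tau'}\int_I\sig_{F,v}\,d\theta\|_1$, where $\tau'=R/\|\gam\|\in[\tau/K,\tau K]$.

Next we decompose $F$ into functions on flow boxes. The parallelogram $\{a:|a\cdot e_\vt^\perp|\le\delta,\ |\ell(a)|\le\delta\}$ has area $4\delta^2/c$ and diameter $O(K^{-2})$. Set $F_{p,\vt}(p+a)=F_p(\ell(a))$ for $a$ in this parallelogram, and $F_{p,\vt}=0$ elsewhere. Put
$$
F^\vt=\frac c{4\delta^2}\int_{M_K}F_{p,\vt}\,dp.
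$$
Then $|F^\vt|\le1$. By (\ref{flat}), $|F^\vt-F|\lesssim KL/T$ at all points at distance at least $2/K$ from $\Sigma$. Replacing $\sig_{F,v}$ by $\sig_{F^\vt,v}$ therefore costs $O(K^{-1}+KL/T)$ in total variation.

Each passage of a trajectory from the box at $p$ to the box at $q$ corresponds to one crossing (\ref{cross}). Since $\ell(v)=1$, this gives
$$
\int_M\langle F_{q,\vt}\circ\phi_{tv},F_{p,\vt}\rangle=\frac1c\sum_wN_\vt(p,q,w)\int\langle F_q(y+t-\ell(w)),F_p(y)\rangle\,dy.
$$
For $\tau'/2\le|t|\le2\tau'$, only vectors with $\tau K^{-2}\le|w|\le\tau K^6$ contribute. With the sum restricted to this range,
\begin{equation}\label{boxes}
\Delta_{\tau'}\sig_{F^\vt,v}=\Delta_{\tau'}\Bigl[\frac c{16\delta^4}\iint\sum_wN_\vt(p,q,w)e^{-2\pi i\om\ell(w)}\langle\what F_q(\om),\what F_p(\om)\rangle\,dp\,dq\Bigr].
\end{equation}

Finally we integrate over $I$, using $d\theta=\cos^2\alpha\,\|\gam\|^{-2}c^{-2}\,d\vt$. At most two arcs $B$ meet the image of $I$ without being contained in it. They account for $\theta$-measure $O(K^{-3}T^{-2})$, and we discard them. On any other arc $B$ we have $c=c_B(1+O(K^{-9}))$ for a constant $c_B$. So we may replace $d\theta$ by $\|\gam\|^{-2}(c_Bc)^{-1}d\vt$, at a total cost of $O(K^{-1}T^{-2})$ in total variation. The factor $c$ in (\ref{boxes}) now cancels, and the arc $B$ contributes at most a constant times
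$$
\frac1{\delta^4\|\gam\|^2c_B}\iiint|P_{B,p,q}(\om\ell)|\,\bigl(|\what F_p(\om)|^2+|\what F_q(\om)|^2\bigr)\,d\om\,dp\,dq.
$$
The factor in front is $O(K^{30}T^{-2})$. Summing over $B$ completes the proof.
\end{proof}

\subsection{Averaging over the group}

\begin{lemma}\label{lem-average}
Let $\gam_0\in\Gam$. Suppose that $|f|\le1$ and that $f$ has Lipschitz constant $L\lesssim\|\gam_0\|$. Let $\gam=\gam_4\gam_3\gam_2\gam_1\gam_0$, where $\gam_1,\dots,\gam_4$ are independent with laws $\mu_{S_1},\dots,\mu_{S_4}$, and $S_4=\tau^AK^8$. Then
$$
\E\,\Ek_\gam(f)\lesssim K^{30}\tau^{-\kappa/8}\sqrt{\log\tau}+\tau^{5r+2}\,\Xi(f\circ\gam_0^{-1};\tau^{A+6},S_1,S_2,S_3).
$$
\end{lemma}

\begin{proof}
{\em Step 1: Fourier expansion.} Replace $\Phi_p$ by its Fej\'er mean
$$
\sum_{|\lam|_\Lam\le\tau^5}b_p(\lam)e^{2\pi i\eta(\lam)}.
$$
By Lemma~\ref{lem-Phi}, the uniform error is $O(\tau^{-1})$, we have $|b_p(\lam)|\lesssim\tau^2$, and
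\begin{equation}\label{b2}
\Bigl(\sum_\lam|b_p(\lam)|^2\Bigr)^{1/2}\lesssim K^{30}\tau^{-\kappa/8}.
\end{equation}
Below, $\lam$ always ranges over these $O(\tau^{5r})$ elements, so $|\lam|\lesssim\tau^5$. Up to $O(\tau^{-1})$, the quantity $\Ek_\gam(f)$ equals
\begin{equation}\label{expand}
\sum_\lam\int_{M_K}b_p(\lam)\,m_p(\lam)\,dp,\qquad m_p(\lam)=\int\langle F_p(y+\ell_\gam(\lam)),F_p(y)\rangle\,dy.
\end{equation}

{\em Step 2: the frame of $\gam$ is almost determined by $\gam_4$.} Write $(u,n)$ for the frame of $\gam$ and $(u',n')$ for the frame of $\gam_4$. Let $v_0=\gam_0e$, where $e$ is a unit vector with $|v_0|=\|\gam_0\|$, and let $v_i=\gam_iv_{i-1}$. By Lemma~\ref{lem-mu}(ii), outside an event of probability $O(S_4^{-1/8})$ we have
$$
|v_i|\ge S_iS_4^{-1/8}|v_{i-1}|,\qquad i=1,\dots,4.
$$
Assume these inequalities. Then $\|\gam\|\ge|v_4|\ge S_4^{1/2}\|\gam_0\|$. Also $|v_4\cdot n|\le1$ and $|v_4\cdot n'|\le|v_3|$, so $v_4$ is nearly parallel to both $u$ and $u'$. For a suitable sign of $(u,n)$ we get
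\begin{equation}\label{frames}
|u-u'|+|n-n'|\lesssim S_4^{-1/2},\qquad L/\|\gam\|\lesssim S_4^{-1/2}.
\end{equation}

{\em Step 3: passage to $\Xk$.} Define
$$
\iota_\lam=\phi_{(\lam\cdot u')u'}\circ\phi_{(\lam\cdot n')n'},\qquad Y_\lam=\{y:|y|\le\delta,\ |y+\lam\cdot n'|\le\delta\}.
$$
These depend only on $\lam$ and $\gam_4$. The map $\iota_\lam$ preserves area, and $(x,\iota_\lam x)\in\Xk(C\tau^5)$ by (\ref{z1}). Put
$$
m'_p(\lam)=\int_{Y_\lam}\langle F(\iota_\lam x),F(x)\rangle\,dy,\qquad\text{where }x=p+yn'.
$$
We claim that (\ref{frames}) implies
\begin{equation}\label{compare}
\int_{M_K}|m_p(\lam)-m'_p(\lam)|\,dp\lesssim\tau^{10}S_4^{-1/2}.
\end{equation}

To see this, write $\lam=s_1n'+s_2u$. By (\ref{flat}), we may slide both arguments of $F$ in $m_p(\lam)$ along $u$ onto the line $p+\R n'$. They become $x=p+yn'$ and $x+s_1n'$, with a rescaled variable $y$. We then slide the second one by $s_2u$. The integrand changes by $O(\tau^5S_4^{-1/2})$. The Jacobian is $1+O(S_4^{-1})$, and the new range of $y$ differs from $Y_\lam$ by a set of length $O(\tau^5S_4^{-1/2})$.

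It remains to compare $\phi_{s_2u}(x+s_1n')$ with $\iota_\lam x$. In the plane, the two paths differ by the triangle with vertices $s_1n'$, $(\lam\cdot n')n'$ and $\lam$, whose area is $O(\tau^{10}S_4^{-1/2})$. Place the vertex $\lam$ at $\iota_\lam x$ and sweep out the triangle by segments from that point. If none of them meets $\Sigma$, the two endpoints coincide. The points from which one of these segments meets $\Sigma$ are covered by $O(1)$ copies of the reflected triangle, drawn from the cone points. Since $\iota_\lam$ preserves area, (\ref{compare}) follows.

Both $m_p$ and $m'_p$ are bounded by one. Hence replacing $m_p$ by $m'_p$ changes the expectation of (\ref{expand}) by $O(\tau^{5r+12}S_4^{-1/8})=O(\tau^{-1})$. We now split $m'_p(\lam)$ according to whether $(x,\iota_\lam x)$ lies in $\Xk_0$.

{\em Step 4: pairs outside $\Xk_0$.} Fix $\gam_4$ and $\lam$, and integrate in $p$ and $y$. This part becomes the integral of $\langle F(x'),F(x)\rangle$ over $\Xk(C\tau^5)\setminus\Xk_0$ against a weight. The weight is $O(\tau^2)$ and does not depend on $\gam_1,\gam_2,\gam_3$. The map $\gam_4^{-1}$ preserves the measure and sends this set into $\Xk(\tau^{A+6})\setminus\Xk_0$. Take the expectation over $\gam_1,\gam_2,\gam_3$, using the symmetry of their laws, and sum over $\lam$. This gives the second term in the lemma.

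{\em Step 5: pairs in $\Xk_0$.} Let $\nu(p,\lam)$ be the length of the set of $y\in Y_\lam$ with $(x,\iota_\lam x)\in\Xk_0$, and let $\bar\nu=\E\,\nu$. The remaining part is at most $\sum_\lam\int|b_p(\lam)|\,\bar\nu(p,\lam)\,dp$.

If $Y_\lam\ne\emptyset$, then $|\lam\cdot n'|\le1$, and so $|\gam_4^{-1}\lam|\le|\lam|+\|\gam_4\|\lesssim S_4$. By Lemma~\ref{lem-mu}(ii),
\begin{equation}\label{nu1}
\bar\nu(p,\lam)\lesssim(1+|\lam|)^{-1}.
\end{equation}
Now fix $\gam_4$, a point $x=p+yn'$, a point $x'$, and $X\ge1$. Consider those $\lam$ with $|\lam|\le X$, $y\in Y_\lam$ and $\iota_\lam x=x'$. They correspond to distinct crossings of the segment $p+[-\delta,\delta]n'$ by the trajectory of $x'$ in the direction $\pm u'$, within time $X$. There are $O(KX)$ such crossings. Sum over the $x'$ with $(x,x')\in\Xk_0$ and integrate in $p$ and $y$. Since $\Xk_0$ has finite measure,
\begin{equation}\label{nu2}
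\int_{M_K}\sum_{|\lam|\le X}\nu(p,\lam)\,dp\lesssim\delta KX\le X.
\end{equation}
By (\ref{nu1}) and (\ref{nu2}), each dyadic range of $1+|\lam|$ contributes $O(1)$ to $\int\sum_\lam\bar\nu^2\,dp$. This integral is therefore $O(\log\tau)$. The Cauchy--Schwarz inequality and (\ref{b2}) give the first term in the lemma, which also absorbs the errors $O(\tau^{-1})$.
\end{proof}

\subsection{The main estimate}
In the next statement, the case $T_0=1$ is enough for absolute continuity. The general case is used to show that every set of positive measure carries spectrum.

\begin{prop}\label{prop-main}
Let $K_0,T_0\ge1$, and consider at most $K_0T_0^2$ disjoint arcs $J$. Suppose that each is equipped with an element $\gam_J\in\Gam$ such that $\|a(T_0,\theta)\gam_J^{-1}\|\le K_0$ on $J$, and with a function $f_J$ such that $|f_J|\le1$ and $f_J$ has Lipschitz constant at most $K_0T_0$. Let $\sig=\sum_J\sig_{f_J,J}$. If $S_1,S_2,S_3\ge\tau\ge1$ and $R=T_0S_1S_2S_3\tau^{A+1}$, then
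$$
\|\Delta_R\sig\|_1\lesssim\tau^{-\eps}+\tau^{5r+3}\,T_0^{-2}\sum_J\Xi(f_J\circ\gam_J^{-1};\tau^{A+6},S_1,S_2,S_3).
$$
The implied constant depends only on $M$ and $K_0$.
\end{prop}

\begin{proof}
We may assume that $\tau$ is large, so that $K\ge K_0$. Let $S_4=\tau^AK^8$ and $T_i=T_{i-1}S_i/K^2$ for $1\le i\le4$. Then $T:=T_4=R/\tau$.

Cut each $J$ into arcs $I$ of length $T^{-2}$ and at most one shorter arc. There are $O(T^2)$ arcs in all. Discard an arc unless it contains a direction $\theta$ which is $(T_i,K)$-good for all $i=1,\dots,4$. By Lemma~\ref{lem-cusp}(i), this costs $O(K^{-2})$.

For a remaining arc $I\subset J$, choose $\gam^{(i)}$ with $\|a(T_i,\theta)(\gam^{(i)})^{-1}\|\le K$, and put $\gam^{(0)}=\gam_J$. Then $\gam_i=\gam^{(i)}(\gam^{(i-1)})^{-1}$ lies in $\Gam_{S_i}$, and
$$
\gam(I):=\gam^{(4)}=\gam_4\gam_3\gam_2\gam_1\gam_J.
$$
By (\ref{good}), a given element equals $\gam(I)$ for $O(K^2)$ arcs $I\subset J$. So Lemma~\ref{lem-mu}(i) gives
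$$
T^{-2}\sum_{I\subset J}\Ek_{\gam(I)}(f_J)\lesssim T^{-2}K^2(S_1S_2S_3S_4)^2\,\E\,\Ek_\gam(f_J)=K^{18}T_0^{-2}\,\E\,\Ek_\gam(f_J),
$$
where $\gam$ is random as in Lemma~\ref{lem-average}, with $\gam_0=\gam_J$. Now apply Lemmas~\ref{lem-window} and~\ref{lem-average} and sum over $J$. The claim follows, since $K^{78}\tau^{-\kappa/8}\sqrt{\log\tau}\lesssim K^{-1}$, $K^{48}\le\tau$, and $KT_0/T\le K^{-1}$.
\end{proof}

\section{Proof of the theorems}\label{sec-proofs}

\subsection{Proof of Theorem~\ref{th-LP}}
We may assume $\|f\|_\Lip\le1$. Apply Proposition~\ref{prop-main} with $T_0=1$, the single arc $J=I$, and $\gam_J=1$. Take
$$
(S_1,S_2,S_3)=(S^{\kappa/2},S^{2C_0+1},S),\qquad S=\tau^{A'}.
$$
If the constant $A'$ is large enough, then all $S_i\ge\tau$, and Lemma~\ref{lem-Xi} gives
$$
\tau^{5r+3}\,\Xi\lesssim\tau^{5r+3+r(A+6)-A'\kappa^2/2}\le\tau^{-1}.
$$
Hence $\|\Delta_R\sig_{f,I}\|_1\lesssim\tau^{-\eps}$. Here $R$ is a fixed power of $\tau$, and $\tau\ge1$ is arbitrary. This proves (\ref{eq-LP}).

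Trivially $\|\Delta_R\sig_{f,I}\|_\infty\lesssim R$, so $\|\Delta_R\sig_{f,I}\|_p\lesssim R^{(p-1-\beta)/p}$. The dyadic decomposition of $\sig_{f,I}$ therefore converges in $L^p$ for $1\le p<1+\beta$. \qed

\subsection{Proof of Theorem~\ref{th-main}}
The functions $f(x)1_J(\theta)$, with $f$ Lipschitz of mean zero and $J\subset I$ an arc, span a dense subspace of $L^2_0(M\times I)$. By Theorem~\ref{th-LP}, the spectrum is absolutely continuous.

We show that for every arc $I$, the maximal spectral type on $L^2_0(M\times I)$ charges every bounded set $E\subset\R$ of positive measure. The type is then Lebesgue. Since $I$ contains infinitely many disjoint arcs, the multiplicity is then infinite almost everywhere. The plan is to construct spectral measures which converge weakly to a positive density and are asymptotically uniformly integrable. Constants may now depend on $I$.

{\em The test functions.} Let $T_0$ be large. By Lemma~\ref{lem-cusp}(i), there is a constant $K_1$, independent of $T_0$, such that at least half of $I$ is $(T_0,K_1)$-good. Cut $I$ into equal arcs of length between $T_0^{-2}/2$ and $T_0^{-2}$. Keep those arcs $J$ which contain a good direction $\theta_J$, and let $\gam_J$ be the corresponding element. Then $a(T_0,\theta)\gam_J^{-1}$ is bounded on $J$. The functional $\ell_J(w)=(\gam_J^{-1}w)\cdot e_{\theta_J}$ has norm $\asymp T_0$.

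Fix a small Euclidean disc $\mathcal D\subset M$, identified with a disc in the plane, and a non-zero smooth function $0\le\chi\le1$ with compact support in $\mathcal D$. Fix a smooth real even function $\zeta$ supported in $[-1/2,1/2]$, with $\|\zeta\|_2=1$. Define functions with values in $L^2(\R)$ by
$$
G_J(x)=\chi(x)\,\zeta(\,\cdot-\ell_J(x)),\qquad f_J=G_J\circ\gam_J.
$$
Then $|f_J|\le1$, the Lipschitz constant of $f_J$ is $O(T_0)$, and
\begin{equation}\label{cov}
\langle G_J(x'),G_J(x)\rangle=\chi(x)\chi(x')\,(\zeta*\zeta)(\ell_J(x'-x)).
\end{equation}
Let $\sig=\sum_J\sig_{f_J,J}$, and let $\sig^0$ be the same sum with each $f_J$ replaced by $f_J-\int f_J$. By (\ref{cov}), $|\int f_J|^2\lesssim1/T_0$. So $\sig-\sig^0$ is an atom at zero of mass $O(1/T_0)$. The measure $\sig^0$ is a countable sum of spectral measures of vectors in $L^2_0(M\times I)$. It suffices to show that $\sig^0(E)>0$ for some $T_0$.

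{\em Short times.} For $\theta\in J$ we have $|\gam_Je_\theta|\lesssim1/T_0$. So there is $c>0$ such that, for $|t|\le cT_0$, a segment with vector $t\gam_Je_\theta$ starting in the support of $\chi$ stays in $\mathcal D$. For these $t$,
$$
\int e^{2\pi i\om t}\,d\sig_{f_J,e_\theta}(\om)=(\zeta*\zeta)\bigl(t\cos(\theta-\theta_J)\bigr)\int\chi(x+t\gam_Je_\theta)\chi(x)\,dx.
$$
This has two consequences. First, by L\'evy's continuity theorem, along a sequence $T_0\to\infty$ the measures $\sig$ and $\sig^0$ converge weakly to $\varrho(\om)\,d\om$, where $\varrho$ is a positive multiple of $|\what\zeta|^2$. The function $\varrho$ is bounded and positive almost everywhere. Second, the Fourier transform of $\sig$ vanishes for $2\le|t|\le cT_0$. Testing against a Fej\'er kernel, we see that every interval of length $1/T_0$ has $\sig$-measure $O(1/T_0)$.

Let $Y\ge1$. It follows that the part of $\sig^0$ cut out by the multiplier $\psi(t/(YT_0))$ has density $O(Y)$. The rest of $\sig^0$ is the sum of $\Delta_R\sig^0$ over $R=2^jYT_0$, $j\ge1$.

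{\em Long times.} Theorem~\ref{th-LP}, applied to each $J$, gives $\|\Delta_R\sig^0\|_1\lesssim T_0^4R^{-\beta}$. The terms with $R>T_0^{5/\beta}$ thus contribute $O(1/T_0)$ in $L^1$.

{\em Intermediate times.} For the remaining $R$, apply Proposition~\ref{prop-main} with
$$
\tau=\min(R/T_0,T_0)^{c_1},\qquad S_2=S_3=\tau,\qquad S_1=R/(T_0\tau^{A+3}),
$$
where $c_1>0$ is a small constant; then $S_1\ge\tau$.

Let $x\ne x'$ be points of $\mathcal D$ and $w=x'-x$. If (\ref{cov}) is non-zero, then $|\ell_J(w)|\le1$. The component of $\gam_J^{-1}w$ along $e_{\theta_J}^\perp$ is $O(1/T_0)$, so $|\gam_J^{-1}w|\lesssim1$. Each element of $\Gam$ equals $\gam_J$ for $O(1)$ arcs, and $\|\gam_J\|\lesssim T_0$. By Lemma~\ref{lem-mu}(i) and (ii),
$$
T_0^{-2}\sum_J|\langle G_J(x'),G_J(x)\rangle|\lesssim\min\bigl(1,(T_0|w|)^{-1}\bigr).
$$
The left side vanishes if either point is outside $\mathcal D$.

In the definition of $\Xi$, the image of a pair under $\gam_2\gam_3$ is an off-diagonal pair in $\Xk(C\tau^{A+8})$. Apply Lemma~\ref{lem-two} to $\gam_1$, with $\rho=T_0^{-1/2}$. We obtain
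$$
T_0^{-2}\sum_J\Xi(G_J;\tau^{A+6},S_1,S_2,S_3)\lesssim\tau^{C_1}T_0^{-1/2},
$$
where $C_1$ depends only on $M$. For small $c_1$, Proposition~\ref{prop-main} now gives $\|\Delta_R\sig\|_1\lesssim\tau^{-\eps}$. There are $O(\log T_0)$ intermediate terms. So their total contribution to $\sig^0$ is $O(Y^{-c_1\eps})+o(1)$ in $L^1$, as $T_0\to\infty$.

{\em Conclusion.} We have shown that, for every Borel set $Z$ and every fixed $Y\ge1$,
$$
\sig^0(Z)\le CY|Z|+CY^{-c_1\eps}+o(1).
$$
Choose a finite union of intervals $E'$ with $|E\triangle E'|\le Y^{-2}$. By weak convergence, $\sig^0(E')\to\int_{E'}\varrho$. Taking $Z=E'\setminus E$, we get
$$
\liminf\sig^0(E)\ge\int_E\varrho\,d\om-O(Y^{-1}+Y^{-c_1\eps}).
$$
The right side is positive for large $Y$, and the theorem follows. \qed

\section{Proof of other results}\label{sec-other}

\begin{proof}[Proof of Corollary~\ref{cor-polygon}]
If the unfolding is a non-arithmetic Veech surface, this is Theorem~\ref{th-main} for a fundamental arc $I$. The remaining regular polygons have $n=3,4,6$ and unfold to a torus. There, for each non-zero vector $k$ of the dual lattice, the flow acts on $e^{2\pi ik\cdot x}L^2(I)$ as multiplication by $e^{2\pi it\,k\cdot e_\theta}$. The spectral type on this subspace is Lebesgue measure on the interval $\{k\cdot e_\theta:\theta\in I\}$. These intervals cover each real number infinitely often.
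\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-decay}]
Assume $|t|\ge1$ and $\|F_i\|_\Lip\le1$. The multiplier of $\Delta_R$ equals one at $\pm R$. So (\ref{eq-LP}) with $R=|t|$ bounds the Fourier transform of $\sig_{f,J}$ at $t$ by $C\|f\|_\Lip^2|t|^{-\beta}$. By polarization, the same bound holds for the correlation of two functions of $x$ over an arc $J$.

Cut the circle into $N$ equal arcs and freeze the variable $\theta$ in $F_1$ and $F_2$ on each of them. This shows that the correlation is $O(N^{-1}+N|t|^{-\beta})$. It remains to take $N\asymp|t|^{\beta/2}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ARW} A. Algom, F. Rodriguez Hertz, Z. Wang, Absolutely continuous convolutions and projections of fractal measures, arXiv:2609.36035.

\bibitem{ACF} F. Arana-Herrera, J. Chaika, G. Forni, Weak mixing in rational billiards, preprint, 2024.

\bibitem{AD} A. Avila, V. Delecroix, Weak mixing directions in non-arithmetic Veech surfaces, {\em J. Amer. Math. Soc.} {\bf 29} (2016).

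\bibitem{AG} A. Avila, S. Gou\"ezel, Small eigenvalues of the Laplacian for algebraic measures in moduli space, and mixing properties of the Teichm\"uller flow, {\em Ann. of Math.} {\bf 178} (2013).

\bibitem{BFLM} J. Bourgain, A. Furman, E. Lindenstrauss, S. Mozes, Stationary measures and equidistribution for orbits of nonabelian semigroups on the torus, {\em J. Amer. Math. Soc.} {\bf 24} (2011).

\bibitem{BuSo} A. I. Bufetov, B. Solomyak, A spectral cocycle for substitution systems and translation flows, {\em J. Anal. Math.} {\bf 141} (2020).

\bibitem{BuSo2} A. I. Bufetov, B. Solomyak, H\"older regularity for the spectrum of translation flows, {\em J. \'Ec. polytech. Math.} {\bf 8} (2021).

\bibitem{CH} J. Chaika, P. Hubert, Circle averages and disjointness in typical translation surfaces on every Teichm\"uller disc, {\em Bull. Lond. Math. Soc.} {\bf 49} (2017).

\bibitem{EM} A. Eskin, H. Masur, Asymptotic formulas on flat surfaces, {\em Ergodic Theory Dynam. Systems} {\bf 21} (2001).

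\bibitem{Forni} G. Forni, Twisted translation flows and effective weak mixing, {\em J. Eur. Math. Soc.} {\bf 24} (2022).

\bibitem{Gerard} P. G\'erard, Microlocal defect measures, {\em Comm. Partial Differential Equations} {\bf 16} (1991).

\bibitem{GJ} E. Gutkin, C. Judge, Affine mappings of translation surfaces: geometry and arithmetic, {\em Duke Math. J.} {\bf 103} (2000).

\bibitem{JS} X. Jin, T. Sahlsten, Absolute continuity of projections and dimension conservation for self-similar sets and measures, arXiv:2609.29301.

\bibitem{JuS} C. Judge, J. Southerland, Affine mappings of translation surfaces: shrinking targets and Diophantine approximation, arXiv:2601.02541.

\bibitem{Katok} A. Katok, Interval exchange transformations and some special flows are not mixing, {\em Israel J. Math.} {\bf 35} (1980).

\bibitem{KS} R. Kenyon, J. Smillie, Billiards on rational-angled triangles, {\em Comment. Math. Helv.} {\bf 75} (2000).

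\bibitem{KMS} S. Kerckhoff, H. Masur, J. Smillie, Ergodicity of billiard flows and quadratic differentials, {\em Ann. of Math.} {\bf 124} (1986).

\bibitem{Margulis} G. A. Margulis, {\em Discrete Subgroups of Semisimple Lie Groups}, Springer, 1991.

\bibitem{MT} H. Masur, S. Tabachnikov, Rational billiards and flat structures, in {\em Handbook of Dynamical Systems}, Vol. 1A, North-Holland, 2002.

\bibitem{Tartar} L. Tartar, H-measures, a new approach for studying homogenisation, oscillations and concentration effects in partial differential equations, {\em Proc. Roy. Soc. Edinburgh Sect. A} {\bf 115} (1990).

\bibitem{Thomine} D. Thomine, Keplerian shear in ergodic theory, {\em Ann. H. Lebesgue} {\bf 3} (2020); arXiv:1802.01418.

\bibitem{Veech84} W. A. Veech, The metric theory of interval exchange transformations I. Generic spectral properties, {\em Amer. J. Math.} {\bf 106} (1984).

\bibitem{Veech89} W. A. Veech, Teichm\"uller curves in moduli space, Eisenstein series and an application to triangular billiards, {\em Invent. Math.} {\bf 97} (1989).

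\end{thebibliography}

\end{document}
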